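\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Int}{\operatorname{int}}

\title[Periodic group actions on spheres and Euclidean spaces]
{Infinite periodic group actions on spheres and Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We construct an infinite $p$-group with two generators
which acts smoothly, properly and effectively on $\RR^4$, and hence acts
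effectively by homeomorphisms on $S^n$ for every $n\geq 4$. This answers in the
negative the Burnside problem for homeomorphism groups of compact manifolds.
For $n\geq 5$ one can also use a free Burnside group of large odd exponent.
The prime $2$ behaves differently: any $2$-group of diffeomorphisms of an acyclic
manifold has a fixed point and is linear, and any $2$-group of homeomorphisms
of a compact connected manifold is locally finite.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result and context}
Two classical theorems govern torsion in linear groups. Jordan's theorem says
that the finite subgroups of $\GL(n,\CC)$ are abelian up to an index bounded in
terms of $n$. The other concerns {\it periodic} groups, those in which every
element has finite order (see \cite[\S 36]{CR}).

\begin{theorem}[Schur]
\label{thm:Schur}
Every finitely generated periodic subgroup of $\GL(n,\CC)$ is finite.
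\end{theorem}

Mundet i Riera \cite{M1} proved that Jordan's theorem remains true for
diffeomorphisms of acyclic manifolds, of integral homology spheres, and of compact
connected manifolds with nonzero Euler characteristic. He later extended this
to homeomorphisms \cite{M2}. We show that Schur's theorem fails on the simplest of these
manifolds. By a $p$-group we mean a group, possibly infinite, in which the
order of every element is a power of $p$. We write $B(m,e)$ for the free Burnside
group of rank $m$ and exponent $e$.

\begin{theorem}
\label{thm:main}
\begin{enumerate}
\item For every odd prime $p$ there is an infinite $p$-group with two generators
which acts smoothly, properly and effectively on $\RR^4$.
\item For every $m\geq 2$ and every sufficiently large odd $e$, the infinite group
$B(m,e)$ acts smoothly, properly and effectively on $\RR^5$.
\end{enumerate}
\end{theorem}

Multiplying by a Euclidean space or half-space and adding a point at infinity gives:

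\begin{corollary}
\label{cor:spheres}
For $n\geq 4$ the groups $\Homeo(S^n)$ and $\Homeo(D^{n+1})$ contain infinite
finitely generated periodic subgroups. For $n\geq 5$ they contain such subgroups
of finite exponent.
\end{corollary}

The {\it Burnside problem for homeomorphism groups}, attributed to Ghys and Farb,
asks whether a finitely generated periodic group of homeomorphisms of a compact
connected manifold must be finite (see \cite{F,GL2,Co,HKR} and the recent note
\cite{Seo}). Corollary \ref{cor:spheres} shows that the answer is no, even if the
exponent is assumed to be finite.

The earlier results known to us are all positive. Rebelo and Silva \cite{RS} treated
some groups of symplectic diffeomorphisms. Guelman and Liousse treated surfaces
of higher genus \cite{GL2}, as well as measure preserving groups and $2$-groups on the
torus \cite{GL1}. On $S^2$, Conejeros \cite{Co} settled the case of $2$-groups of
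finite exponent, and Hurtado, Kocsard and Rodriguez Hertz \cite{HKR} that of groups
of finite exponent which act smoothly and preserve area. In arbitrary dimension,
Csik\'os, Pyber and Szab\'o \cite{CPS} proved that the {\it finite} groups acting
effectively on a given compact manifold are nilpotent up to bounded index.

Our actions on spheres are smooth except at one point, and that exception cannot be
removed (see Subsection \ref{ss:infinity}). We do not decide the Burnside
problem for diffeomorphisms of compact manifolds, nor for homeomorphisms of $S^2$
and $S^3$.

\subsection{The prime two}
The restriction to odd primes in Theorem \ref{thm:main} is necessary.

\begin{theorem}
\label{thm:two}
Let $\Gamma$ be a $2$-group acting effectively on an $n$-manifold $X$.
\begin{enumerate}
\item If $X$ is $\FF_2$-acyclic and the action is smooth, then $\Gamma$ has a
fixed point and is isomorphic to a subgroup of $\GL(n,\RR)$.
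\item If $X$ is compact and connected and the action is continuous, then
$\Gamma$ has an abelian subgroup of finite index.
\end{enumerate}
In both cases $\Gamma$ is locally finite.
\end{theorem}

Statement (2) is a short deduction from theorems of Mann--Su and Shunkov.
Together with Theorem \ref{thm:main} we obtain a complete answer for $p$-groups.

\begin{corollary}
Let $n\geq 4$ and let $p$ be a prime. All finitely generated $p$-subgroups of
$\Homeo(S^n)$ are finite if and only if $p=2$. The same holds for $\Diff(\RR^n)$.
\end{corollary}

\subsection{Finite vs. periodic groups}
Theorem \ref{thm:two}(1) uses the geometric idea in \cite{M1}. On an acyclic manifold, Smith theory
gives each finite $p$-group a nonempty connected fixed submanifold, and the group
is recovered from its linear action along that submanifold. For $p=2$ we iterate
this on smaller and smaller fixed submanifolds and find that it extends to
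infinite groups. For odd $p$ we prescribe a fixed
point and a faithful linear representation for each of a sequence of cyclic
$p$-groups, and assemble these local models into an action of a noncyclic
$p$-group on an acyclic manifold. All stabilizers are cyclic, so the argument of
\cite{M1} shows that the group cannot be finite. The other ingredient of \cite{M1},
the reduction to groups whose order involves two primes, is needed only for
Corollary \ref{cor:JS}.

Several further ideas are borrowed. Gromov proposed building infinite periodic
groups from negatively curved $2$-dimensional orbispaces \cite[\S 4.5]{Gr}; see also
\cite{GH}. We prove the version we need, in which the orbispaces are nested.
Trading negative curvature for excess angle is used in \cite{Bro}. Thickening a
complex to obtain a proper action on a contractible manifold, and passing from
$\RR^n$ to $S^n$, are familiar for torsion free groups; compare \cite{BKK,W}.
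The collapsing property which lets us identify our manifold with $\RR^4$ is the one
studied in \cite{CT}. Theorem \ref{thm:main}(2) rests on Ol'shanskii's
description of free Burnside groups \cite{O}. Theorem \ref{thm:main}(1) uses no
previous solution of a Burnside problem.

\subsection{Contents and notation}
Section \ref{s:prelim} collects standard facts. In Section \ref{s:killing} we
show how to give an element finite order while preserving negative curvature.
Section \ref{s:thick} turns a sequence of complexes into an action on a
$4$-manifold. Theorem \ref{thm:main} is proved in Section \ref{s:main}, and
Theorem \ref{thm:two} in Section \ref{s:two}.

Groups are discrete. We write $X^G$ for the fixed point set of $G$,
$\la\!\la g\ra\!\ra$ for the normal closure of $g$, and $\bar a$ for the reverse of
an oriented edge $a$.

\section{Preliminaries}
\label{s:prelim}

\subsection{Fixed points and linearization}
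For the first statement below see \cite[Lemma 2.1]{M1}. The second is Smith's
theorem \cite[Chap. III]{Br}.

\begin{lemma}
\label{lemma:Smith}
Let a finite group $G$ act smoothly on a connected manifold $X$ without boundary.
\begin{enumerate}
\item The closed set $X^G$ is a submanifold. If the action is nontrivial, its
components have dimension less than $\dim X$. If the action is effective and
$x\in X^G$, then $G$ acts faithfully on $T_xX$.
\item If $G$ is a $p$-group and $X$ is $\FF_p$-acyclic, then $X^G$ is
$\FF_p$-acyclic. In particular it is nonempty and connected.
\end{enumerate}
\end{lemma}

\subsection{Orbicomplexes}
A {\it complex} is a CW complex of dimension at most $2$ whose faces are polygons
attached along edge paths. Loops and multiple edges are allowed. The link $L_v$
of a vertex $v$ is the graph with one vertex for each oriented edge starting at $v$
and one edge for each corner of a face at $v$.

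An {\it orbicomplex} is a finite connected complex $K$, not a point, with the
following data at each vertex $v$: a cyclic group $G_v$ of odd order, a graph
$\Lambda_v$ with a free action of $G_v$, and an identification
$\Lambda_v/G_v=L_v$. We call $v$ {\it singular} if $G_v\neq 1$. A neighborhood of $v$
is the quotient by $G_v$ of the cone on $\Lambda_v$. This makes $K$ an orbispace,
or equivalently a complex of groups with trivial edge and face groups
\cite[Chap. III.$\mathcal C$]{BH}. We denote its fundamental group by $\pi(K)$.

Suppose that $\pi(K)\to\Gamma$ is surjective, and injective on every $G_v$.
The corresponding covering $K^{\Gamma}$ is an ordinary connected, locally finite
complex, whose fundamental group is the kernel. The group $\Gamma$ acts freely on
the complement of the vertices of $K^\Gamma$. A vertex over $v$ has link
$\Lambda_v$ and stabilizer isomorphic to $G_v$. When $\Gamma=\pi(K)$ we write
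$\wt K$ for $K^\Gamma$.

We write $K\leq K'$ if $K'$ is obtained from $K$ by finitely many subdivisions and
additions of cells. Here vertices created by subdivision are nonsingular. An old
vertex $v$ keeps its group, and $\Lambda_v$ is subdivided and enlarged
equivariantly. There is then a natural morphism $\pi(K)\to\pi(K')$.

\subsection{Curvature and free edges}
Let $\kappa\leq 0$. Suppose that the edges of $K$ have lengths and that its faces
are nondegenerate geodesic triangles of curvature $\kappa$ with those side
lengths. The angles at the corners give lengths to the edges of each $\Lambda_v$.
Points in different components of $\Lambda_v$ are at infinite distance.
The following is due to Gromov and Haefliger; see
\cite[II.5.2, II.5.6 and III.$\mathcal C$.4.17]{BH}.

\begin{theorem}
\label{thm:GH}
If all embedded cycles in all the graphs $\Lambda_v$ have length at least $2\pi$,
then each $G_v$ injects in $\pi(K)$, and $\wt K$ is a $\CAT(\kappa)$ space.
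\end{theorem}

In this situation an element of $\pi(K)$ of finite order fixes a point of $\wt K$,
and so is conjugate into some $G_v$. An element of infinite order translates a
geodesic line, called an axis \cite[II.2.8, II.6.8 and II.6.10]{BH}.

We call $K$ {\it strict} if its triangles are Euclidean and all embedded cycles in
all the $\Lambda_v$ have length greater than $2\pi$.

An edge of a complex is {\it free} if exactly one side of exactly one face is
attached to it. A {\it collapse} removes such an edge together with its face. We
call a complex {\it thin} if every finite subcomplex which has a face has a free
edge. Every finite subcomplex of a thin complex collapses to a graph.

\begin{lemma}
\label{lemma:thin}
If $K$ is strict then $\wt K$ is thin.
\end{lemma}
\begin{proof}
Suppose that a finite subcomplex $A\subset\wt K$ has a face but no free edge. For each
side of each triangle of $A$, choose a different side of a triangle of $A$ attached
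to the same edge. Start at an interior point of a triangle and move in a straight
line, using these choices to cross edges. Unfolding finite sequences of triangles
in the plane shows that only countably many initial directions lead to a vertex.
Any other direction gives a local geodesic of infinite length in $A$. In a
$\CAT(0)$ space local geodesics are geodesics, and this contradicts the compactness
of $A$.
\end{proof}

\section{Killing powers in negatively curved orbicomplexes}
\label{s:killing}

\begin{theorem}
\label{thm:killing}
Let $K$ be a strict orbicomplex and let $w\in\pi(K)$ have infinite order. Then $w$
is a power of an element $u\in\pi(K)$ with the following property. For every
sufficiently large odd $n$ there is a strict orbicomplex $K'\geq K$ such that
$\pi(K)\to\pi(K')$ is surjective with kernel $\la\!\la u^n\ra\!\ra$. Moreover $K'$ has
exactly one new singular vertex, and its group is $\ZZ/n$.
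\end{theorem}

The metric of $K'$ is not required to extend that of $K$. The plan is to shorten
an axis of $w$ until it covers a single loop edge, and then to attach a cone to
that loop.

Put $\Pi=\pi(K)$. A {\it turn} in $\wt K$ is a pair $(a,b)$ of oriented edges such
that $b$ starts where $a$ ends. Its {\it angle} is the distance between $\bar a$
and $b$ in the link of that vertex. A {\it $w$-line} of period $r\geq 1$ is an edge
path $(a_i)_{i\in\ZZ}$ in $\wt K$ such that, for all $i$, we have $wa_i=a_{i+r}$
and the turn $(a_i,a_{i+1})$ has angle greater than $\pi$.

\begin{lemma}
\label{lemma:line}
Some subdivision of $K$, in which no edge has both ends singular, admits a strict
metric for which there is a $w$-line.
\end{lemma}
\begin{proof}
Replace each triangle by the triangle of curvature $\kappa<0$ with the same side
lengths. There are finitely many embedded cycles in the graphs $\Lambda_v$, so for
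$\kappa$ close to $0$ Theorem \ref{thm:GH} applies. Let $\ell$ be an axis of $w$ for
this metric. Its image in $K$ is a finite union of geodesic segments, each lying
in a cell.

Cut each triangle into convex polygons along the chords containing these segments.
Insert vertices so that the image of $\ell$ is a subcomplex, bisect all edges,
and cone each polygon from an interior point. Now $\ell$ is an edge path and no
edge has both ends singular. The metric has not changed. Hence embedded cycles in
the links of $\wt K$ have length at least $2\pi$, and the turns of $\ell$ have angle
at least $\pi$.

Finally, replace each of the new triangles by the Euclidean triangle with the same
side lengths. Every corner angle increases strictly, so both inequalities become
strict.
\end{proof}

The next lemma is where the absence of involutions matters.

\begin{lemma}
\label{lemma:shortcut}
Let $K$ be strict, let $\ell$ be a $w$-line, and let $(a,b)$ be a turn of $\ell$
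with $b\notin\Pi a$. Call a turn of $\ell$ special if it is a translate of $(a,b)$
or of $(\bar b,\bar a)$. There is a strict orbicomplex $K'\geq K$, with the same
vertices and fundamental group, which has a $w$-line of smaller period. This line
is obtained by replacing each special turn of $\ell$ by a single edge.
\end{lemma}
\begin{proof}
Choose $\delta>0$ such that the angle of $(a,b)$ exceeds $\pi+\delta$. Let $\eta>0$
be a lower bound for the corner angles of $K$, and take
$$0<\epsilon<\min\{\delta,\eta/2,\pi/3\}.$$
Add to $\wt K$ an edge $c$ from the start of $a$ to the end of $b$, and a Euclidean
triangle with sides $a,b,c$ and angle $\pi-\epsilon$ between $a$ and $b$. Add also a
translate of these two cells for each nontrivial element of $\Pi$. The result
deformation retracts to $\wt K$, so its quotient by $\Pi$ is an orbicomplex $K'$ with
$\pi(K')=\Pi$.

Links change in two ways. Each new triangle contributes a {\it chord} of length
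$\pi-\epsilon$, joining two old vertices of a link which were at distance greater
than $\pi+\delta$. It also contributes two pendant edges, whose tips are the two ends
of its copy of $c$. No two chords have the same pair of endpoints. Indeed, an element
of $\Pi$ preserving the set $\{\bar a,b\}$ lies in a vertex group and so has odd
order. It therefore fixes the edge $b$, and is trivial.

An embedded cycle in a link contains no pendant edge. If it contains no chord, it is
longer than $2\pi$ by hypothesis. If it contains exactly one, it is longer than
$(\pi-\epsilon)+(\pi+\delta)>2\pi$. If it contains exactly two, it must also contain
an old edge, so its length is at least $2\pi-2\epsilon+\eta>2\pi$. With three or more
chords its length is at least $3\pi-3\epsilon>2\pi$. Hence $K'$ is strict.

Consider a nonspecial turn $(x,y)$ of $\ell$. No chord joins $\bar x$ to $y$. So a
path from $\bar x$ to $y$ which uses a chord also uses an old edge or a second
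chord, and is longer than $\pi$. Thus the angle of $(x,y)$ is still greater than
$\pi$.

Two consecutive turns of $\ell$ cannot both be special, because their common edge
would lie in
$$(\Pi b\cup\Pi\bar a)\cap(\Pi a\cup\Pi\bar b).$$
This set is empty, since $b\notin\Pi a$ and no element of $\Pi$ reverses an edge.
We may therefore replace all special turns simultaneously by the corresponding
translates of $c$ or $\bar c$. The resulting path is $w$-invariant and has smaller
period. Each of its turns comes from a nonspecial turn $(x,y)$ of $\ell$, by
possibly replacing $\bar x$, $y$ or both by the tip of a pendant edge attached
there. This does not decrease the angle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:killing}]
Take a $w$-line $\ell$ as in Lemma \ref{lemma:line}. Suppose that it has a turn
$(a,b)$ at a singular vertex. Then $a$ ends at a singular vertex and $b$ does not,
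so $b\notin\Pi a$ and Lemma \ref{lemma:shortcut} applies. The new edges have
nonsingular ends, so we can repeat this. The period decreases each time, and after
finitely many steps $\ell$ avoids the singular vertices.

We go on applying Lemma \ref{lemma:shortcut} for as long as possible. This gives a
strict orbicomplex $K_1\geq K$ with $\pi(K_1)=\Pi$, and a $w$-line $(a_i)$, of period
$r$ say, which avoids the singular vertices and has all its edges in $\Pi a_0$.
At most one edge of $\Pi a_0$ starts at a given nonsingular vertex. Writing
$a_1=ua_0$, it follows by induction that $a_i=u^ia_0$ for $i\geq 0$. Hence $w=u^r$.

The edge $a_0$ projects to a loop $a$ in $K_1$, based at a nonsingular vertex $v$
and representing the conjugacy class of $u$. The distance between $\bar a$ and $a$
in $\Lambda_v$ exceeds $\pi+\delta$ for some $0<\delta<\pi$. Let $n\geq 3\pi/\delta$
be odd and put $\theta=3\pi/n$.

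Add to $K_1$ a vertex $o$, an edge from $o$ to $v$, and an isosceles Euclidean
triangle of apex angle $\theta$. The base of the triangle is attached to $a$ and both
legs to the new edge. The link $L_o$ is a circle of length $\theta$. Put
$G_o=\ZZ/n$ and let $\Lambda_o$ be the connected $n$-fold covering of $L_o$, which has
length $3\pi$. The graph $\Lambda_v$ acquires one path of length $\pi-\theta$ from
$\bar a$ to $a$, so every new embedded cycle in it is longer than
$(\pi-\theta)+(\pi+\delta)\geq 2\pi$. The resulting orbicomplex $K'$ is therefore
strict. By van Kampen's theorem, $\pi(K')=\Pi/\la\!\la u^n\ra\!\ra$.
\end{proof}

\section{Actions on four dimensional thickenings}
\label{s:thick}

Metrics play no role in this section. Let $K$ be an orbicomplex. For each vertex $v$
fix a faithful character of $G_v$, and let $G_v$ act on the unit ball
$B^4\subset\CC^2$ by the corresponding scalars. This action is free away from the
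origin. A {\it thickening} of $K$ is a compact oriented smooth $4$-orbifold $N$ with
a handle decomposition of the following form.
\begin{enumerate}
\item There is a $0$-handle $B^4/G_v$ for each vertex $v$. The graph $\Lambda_v$ is
embedded equivariantly in $S^3$. A regular neighborhood of its quotient
$L_v\subset S^3/G_v$ is divided into a ball around each vertex and a tube along each
edge.
\item There is a $1$-handle $D^1\times D^3$ for each edge of $K$, attached along the
two balls which correspond to its ends.
\item There is a $2$-handle for each face of $K$. Its attaching region consists of the
tubes corresponding to its corners and, for each of its sides, a strip
$D^1\times D^2\subset D^1\times\partial D^3$ on the corresponding $1$-handle.
\end{enumerate}
The orbifold $N$ deformation retracts, as an orbispace, to a copy of $K$. Thus it has
fundamental group $\pi(K)$. The covering $N^{\Gamma}$ corresponding to $K^\Gamma$ is
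a manifold, with one ordinary handle for each cell of $K^\Gamma$.

\begin{lemma}
\label{lemma:extend}
Every orbicomplex has a thickening. If $K\leq K'$ and $N$ is a thickening of $K$, then
there is a thickening $N'\supseteq N$ of $K'$ such that the inclusion induces the
natural morphism $\pi(K)\to\pi(K')$.
\end{lemma}
\begin{proof}
Every subdivision is a composition of two operations: splitting an edge at a
point, and splitting a face along an arc between two of its corners. Neither requires
changing $N$. For the first, we declare the middle third of the $1$-handle to be a
$0$-handle. For the second, let $\alpha$ be the corresponding arc in the core of the
$2$-handle $D^2\times D^2$, with neighborhood $\alpha\times D^1$. We declare
$\alpha\times D^1\times D^2$ to be a $1$-handle. The two remaining pieces are
$2$-handles, each passing over it once.

It remains to add cells one at a time, which also proves the first assertion.
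For a vertex we add a $0$-handle. For an edge we attach a $1$-handle, compatibly with
the orientation, along two small balls disjoint from the regions already in use.

For a face we need an attaching circle. For each side, choose an unused arc
$D^1\times\{q\}$ on the boundary of the corresponding $1$-handle. A corner at $v$
determines a $G_v$-orbit of new edges of $\Lambda_v$. Pick one of these edges. Its ends
specify two balls in $S^3$, and the chosen arcs specify a point on the boundary of
each. The exterior in $S^3$ of the neighborhood of the graph constructed so far is
connected, so we can join the two points by an arc in it. By general position
in dimension $3$, the arcs for the various corners can be chosen to have disjoint
embedded images in the manifolds $S^3/G_v$. Together with the arcs on the $1$-handles
they form an embedded circle in the boundary. Its normal bundle is trivial because the
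boundary is oriented. We attach a $2$-handle along it with any framing.
\end{proof}

\begin{lemma}
\label{lemma:manifold}
Let $K_0\leq K_1\leq\cdots$ be orbicomplexes such that all the morphisms
$\pi(K_j)\to\pi(K_{j+1})$ are surjective, and let $\Gamma=\varinjlim\pi(K_j)$. Assume
that all vertex groups inject in $\Gamma$. Then $\Gamma$ acts smoothly, properly and
effectively, with cyclic stabilizers, on a simply connected $4$-manifold $W$ without
boundary such that
$$H_*(W;\ZZ)\simeq\varinjlim H_*(K_j^{\Gamma};\ZZ).$$
If all the complexes $K_j^{\Gamma}$ are thin, then $W$ is diffeomorphic to $\RR^4$.
\end{lemma}
\begin{proof}
Choose thickenings $N_0\subseteq N_1\subseteq\cdots$ by Lemma \ref{lemma:extend}. Their
interiors form an increasing sequence of orbifolds, each open in the next. Let $O$ be
the union of these interiors. It is a $4$-orbifold without boundary, with fundamental
group $\Gamma$. Its local groups inject in $\Gamma$, so its universal covering $W$ is
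a manifold. The deck action is smooth, proper and effective, and its nontrivial
stabilizers are vertex groups. Since $W$ is the increasing union of the open sets
$\Int N_j^{\Gamma}$, we obtain the formula for its homology.

Assume now that the $K_j^\Gamma$ are thin. We claim that any compact set $C\subset W$
lies in the interior of a smooth closed $4$-ball.

For some $j$ we have $C\subset\Int N_j^{\Gamma}$. Choose a finite connected subcomplex
$A\subset K_j^\Gamma$ containing all the cells whose handles meet $C$, and let $N(A)$
be the union of the handles of the cells of $A$. Then $C\subset\Int N(A)$. If $A$ has
a free edge, the attaching circle of the adjacent $2$-handle meets the belt sphere
of its $1$-handle transversely in one point, and no other $2$-handle of $N(A)$
passes over that $1$-handle. So the two handles cancel. Since $A$ collapses to a
connected graph, $N(A)$ is diffeomorphic to a ball with $1$-handles. After removing a
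small collar we obtain a compact submanifold $H\subset W$ which contains $C$ and
consists of a ball $B$ and finitely many $1$-handles.

Let $B'$ be a ball slightly larger than $B$. The manifold $W\setminus\Int B$ is simply
connected. Hence the cores of the $1$-handles are homotopic in it, relative to their
endpoints, to disjoint arcs inside $\Int B'$. A generic homotopy of a $1$-manifold in a
$4$-manifold is an isotopy. By isotopy extension, $B$ and the cores lie in the
interior of a smooth ball. An ambient isotopy shrinks $H$ into any neighborhood of the
union of $B$ and the cores, so $H$ too lies in the interior of a smooth ball. This proves
the claim.

Consequently $W$ is the union of smooth closed balls $B_i$ with $B_i\subset\Int B_{i+1}$.
By the disk theorem \cite[Chap. 8, \S 3]{H}, each $B_{i+1}\setminus\Int B_i$ is
diffeomorphic to $S^3\times[0,1]$. It follows that $W$ is a ball with an infinite
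collar, and so is diffeomorphic to $\RR^4$.
\end{proof}

\section{Actions of periodic groups on Euclidean spaces and spheres}
\label{s:main}

\subsection{Proof of Theorem \ref{thm:main}(1)}
Fix an odd prime $p$. Let $K_0$ be a wedge of two circles, with no singular vertex.
It is strict, because its link has no edges. Enumerate the free group $\pi(K_0)$ as
$w_1,w_2,\dots$.

We define inductively strict orbicomplexes $K_j$ whose vertex groups are
$p$-groups and whose fundamental groups are quotients of $\pi(K_0)$. If the image of
$w_j$ in $\pi(K_{j-1})$ has finite order, put $K_j=K_{j-1}$. Otherwise obtain $K_j$
by applying Theorem \ref{thm:killing} to that image, with $n>1$ a large power of $p$.
In both cases $w_j$ has finite order in $\pi(K_j)$. It is therefore conjugate into a
vertex group, and its order is a power of $p$. Hence
$$\Gamma=\varinjlim\pi(K_j)$$
is a $p$-group with two generators. Every relator that we have added is a $p$-th
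power, so $\Gamma$ surjects onto $(\ZZ/p)^2$.

By Theorem \ref{thm:GH}, a vertex group of $K_j$ injects in $\pi(K_i)$ for all
$i\geq j$, and hence in $\Gamma$. So Lemma \ref{lemma:manifold} gives an action of
$\Gamma$ on a $4$-manifold $W$.

We next check that each $K_j^\Gamma$ is thin. Let $A\subset K_j^\Gamma$ be a finite
subcomplex which has a face. We may assume that $A$ is connected. The image of
$\pi_1(A)$ in
$$\pi_1(K_j^\Gamma)=\ker\bigl(\pi(K_j)\to\Gamma\bigr)$$
is finitely generated, so it becomes trivial in $\pi(K_i)$ for some $i\geq j$. Now
$K_j^\Gamma$ is the preimage of $K_j$ in $K_i^\Gamma$, so a subdivision $A'$ of $A$ is a
subcomplex of $K_i^\Gamma$. By the choice of $i$, the inclusion of $A'$ lifts to an
embedding in the universal covering $\wt K_i$. By Lemma \ref{lemma:thin}, $A'$ has a
free edge. This edge cannot lie inside a face of $A$, since it would then have two sides
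attached to it. So it is part of an edge of $A$, and that edge is free in $A$.

Lemma \ref{lemma:manifold} now shows that $W$ is diffeomorphic to $\RR^4$.

Finally, suppose that $\Gamma$ were finite. By Lemma \ref{lemma:Smith}(2) it would fix a
point of $W$. Since stabilizers are cyclic, $\Gamma$ would be cyclic. This is
impossible, because $\Gamma$ surjects onto $(\ZZ/p)^2$. \qed

\subsection{Proof of Theorem \ref{thm:main}(2)}
We use two known results. The first expresses the asphericity of Ol'shanskii's
presentation of the free Burnside group; see \cite[\S\S 18--19 and 31--32]{O} and
also \cite{I}.

\begin{theorem}
\label{thm:Olshanskii}
Let $m\geq 2$ and let $e$ be a sufficiently large odd integer. The group
$\Gamma=B(m,e)$ is infinite and has a presentation
$$\Gamma=F/R=\la x_1,\dots,x_m\mid A_1^e,A_2^e,\dots\ra$$
in which every $A_j$ has order $e$ in $\Gamma$, and for which the map
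$$\bigoplus_j\ZZ[\Gamma/\la A_j\ra]\longrightarrow R/[R,R],\qquad
g\la A_j\ra\longmapsto gA_j^eg^{-1},$$
is an isomorphism.
\end{theorem}

The second is due to Stallings \cite{St}.

\begin{theorem}
\label{thm:Stallings}
If $V$ and $V'$ are contractible smooth manifolds without boundary, both of positive
dimension, and $n=\dim V+\dim V'\geq 5$, then $V\times V'$ is diffeomorphic to $\RR^n$.
\end{theorem}

Let $K_0$ be a wedge of $m$ circles. Obtain $K_j$ from $K_{j-1}$ by attaching the cone
on a circle along the edge path $A_j$. Give the apex $o$ the group $G_o=\ZZ/e$, and let
$\Lambda_o$ be the connected $e$-fold covering of its link. Then
$$\pi(K_j)=\la x_1,\dots,x_m\mid A_1^e,\dots,A_j^e\ra.$$
The direct limit of these groups is $\Gamma$. The vertex groups inject in $\Gamma$
because each $A_j$ has order $e$.

The union $Y$ of the complexes $K_j^\Gamma$ consists of the Cayley graph of $\Gamma$ and
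one disk for each $j$ and each coset $g\la A_j\ra$. That disk is attached along the
loop at $g$ which reads $A_j^e$. The first homology group of the Cayley graph is
$R/[R,R]$, and the map in Theorem \ref{thm:Olshanskii} sends each disk to its
boundary. Hence $Y$ is acyclic.

The simply connected manifold $W$ given by Lemma \ref{lemma:manifold} has the
homology of $Y$, so it is contractible. Let $\Gamma$ act on $W\times\RR$, trivially on
the second factor. This action is smooth, proper and effective, and
$W\times\RR$ is diffeomorphic to $\RR^5$ by Theorem \ref{thm:Stallings}. \qed

\subsection{The point at infinity}
\label{ss:infinity}
An effective action on $\RR^k$ gives effective actions on $\RR^n$ and on
$\RR^n\times[0,\infty)$ for all $n\geq k$. Every homeomorphism of a locally compact
Hausdorff space extends uniquely to its one point compactification. Here these
compactifications are $S^n$ and $D^{n+1}$, and Corollary \ref{cor:spheres} follows.

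The resulting actions on $S^n$ are not smooth for any smooth structure.
If one of them were, its derivative at the fixed point $\infty$ would be injective on
every finite subgroup, by Lemma \ref{lemma:Smith}(1). Since the group is periodic, it
would embed in $\GL(n,\RR)$, contradicting Theorem \ref{thm:Schur}.

\section{Actions of $2$-groups}
\label{s:two}

\subsection{Proof of Theorem \ref{thm:two}(1)}
Passing to the interior, we may assume that $X$ has no boundary. Let $\mathcal S$ be
the set of $\FF_2$-acyclic submanifolds of $X$ which have no boundary and are closed
as subsets. For $Y\in\mathcal S$, write $Y\to Y'$ if $Y'=Y^g$ for some $g\in\Gamma$
which preserves $Y$ and acts on it with order exactly $2$. By Lemma \ref{lemma:Smith},
we then have $Y'\in\mathcal S$ and $\dim Y'<\dim Y$. Write $Y\Rightarrow Y'$ if $Y'$ is
reached from $Y$ by finitely many such steps, possibly none. Call $Y$ {\it terminal}
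if no step starts at $Y$.

\begin{lemma}
\label{lemma:steps}
Let $H'\leq H\leq\Gamma$. Suppose that $H$ preserves $Y\in\mathcal S$ and acts on it
through a finite group. Then $Y^{H'}\Rightarrow Y^H$.
\end{lemma}
\begin{proof}
The images of $H'$ and $H$ in $\Diff(Y)$ are finite $2$-groups. They are therefore
joined by a chain $P_0\leq P_1\leq\dots\leq P_k$ in which each group has index $2$ in
the next. Each $Y^{P_i}$ lies in $\mathcal S$ by Lemma \ref{lemma:Smith}. The group
$P_{i+1}$ preserves $Y^{P_i}$ and acts on it through $P_{i+1}/P_i$. So either
$Y^{P_i}=Y^{P_{i+1}}$ or $Y^{P_i}\to Y^{P_{i+1}}$.
\end{proof}

We claim that for every $Y\in\mathcal S$ there is a unique terminal $t(Y)$ with
$Y\Rightarrow t(Y)$. The argument is that of Newman's diamond lemma.
Existence holds because the dimension drops at each step.
We prove uniqueness by induction on $\dim Y$. It is clear if $Y$ is terminal.
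Otherwise it suffices to show that $t(Y^g)=t(Y^h)$ for any two steps
$Y\to Y^g$ and $Y\to Y^h$.

The elements $g$ and $h$ act on $Y$ as involutions, and $gh$ has finite order. So
$H=\la g,h\ra$ acts on $Y$ through a finite dihedral group. By Lemma \ref{lemma:steps},
we have $Y^g\Rightarrow Y^H$ and $Y^h\Rightarrow Y^H$. The induction hypothesis gives
$t(Y^g)=t(Y^H)=t(Y^h)$, which proves the claim.

For any $g\in\Gamma$, Lemma \ref{lemma:steps} gives $X\Rightarrow X^g$. Hence
$t(X)=t(X^g)\subseteq X^g$. So the nonempty set $t(X)$ is fixed pointwise by $\Gamma$.
Take $x\in t(X)$. By Lemma \ref{lemma:Smith}(1), the representation
$\Gamma\to\GL(T_xX)$ is injective on every cyclic subgroup, and so it is injective.
By Theorem \ref{thm:Schur}, $\Gamma$ is locally finite. \qed

\subsection{Proof of Theorem \ref{thm:two}(2)}
Mann and Su \cite[Theorem 2.5]{MS} proved that for each compact connected manifold $X$
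there is a bound on the integers $r$ such that $(\ZZ/2)^r$ acts continuously and
effectively on $X$. Hence every abelian subgroup of $\Gamma$ has finitely many
elements of order $2$. It is therefore a finite direct sum of cyclic and quasicyclic
$2$-groups, and satisfies the descending chain condition on subgroups.

A theorem of Shunkov (see \cite{Sh} and \cite{SS}) states that a $2$-group all of whose
abelian subgroups satisfy the descending chain condition is a Chernikov group. This
means that it has a subgroup of finite index which is a finite direct sum of
quasicyclic groups. In particular $\Gamma$ has an abelian subgroup of finite index.
Being periodic, $\Gamma$ is locally finite. \qed

\medskip

For the manifolds considered in \cite{M1}, the index can be bounded uniformly.

\begin{corollary}
\label{cor:JS}
Let $X$ be a smooth manifold which is acyclic, or an integral homology sphere, or compact
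and connected with $\chi(X)\neq 0$. There is a constant $C$ such that every
$2$-subgroup of $\Diff(X)$, finite or not, has an abelian subgroup of index at most $C$.
\end{corollary}
\begin{proof}
We may assume that $X$ is connected, since $S^0$ is a trivial case. By
\cite[Theorem 1.2]{M1} there is an integer $C$ which works for all finite subgroups of
$\Diff(X)$. Let $\Gamma\leq\Diff(X)$ be a $2$-group. It is locally finite by
Theorem \ref{thm:two}.

Call a coloring of a subgroup of $\Gamma$ with $C$ colors {\it good} if the elements
$x^{-1}y$, where $x$ and $y$ have the same color, commute with one another. Every
finite subgroup has a good coloring, given by the left cosets of an abelian subgroup.
By compactness, $\Gamma$ has a good coloring. The corresponding elements $x^{-1}y$
generate an abelian subgroup, and each color class lies in one of its left cosets.
Its index is therefore at most $C$.
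\end{proof}

\end{document}
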